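# Negative K-theory of regular coherent commutative rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every field we construct a commutative local unique factorization domain $S$ such that every finitely presented $S$-module has a finite free resolution of length at most two, and yet $K_{-n}(S)\neq0$ for every $n\ge2$. In characteristic zero we also have $K_0(S[t_1,t_2])\ne K_0(S)$. Thus vanishing of negative $K$-theory and homotopy invariance both fail for regular coherent rings. The conjectures of Schlichting and of Antieau–Gepner–Heller on negative $K$-theory fail already for the standard $t$-structure of an affine scheme. The main tool is the theorem that integral cdh cohomology is unchanged on passing to $GL_r$-invariants, in any characteristic.

## 1. Introduction

All rings are commutative. A ring is *regular coherent* if every finitely presented module has a finite resolution by finitely generated projective modules. Equivalently, the standard $t$-structure restricts to a bounded $t$-structure on perfect complexes.

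A regular noetherian ring has no negative $K$-groups, and its $K$-theory is unchanged by adjoining polynomial variables. The question of how far these two theorems extend to regular coherent rings goes back to Bass [Ba] and Gersten [Ge].

### Previous results

For a regular coherent ring $R$ one has $K_{-1}(R)=0$ [Ba, Sc], and $K_n(R)=K_n(R[t])$ for $n\ge1$ [Wa, Sw]. Both theorems hold in full if all polynomial rings over $R$ are coherent; see [Ge] and [AGH, §3.5]. This applies to valuation rings [KM]. An example of Soublin shows that coherence can be lost on adjoining a variable. As explained in [AGH, §3.4], this defeats the known proofs, but it does not decide whether the conclusions hold.

Schlichting [Sc] conjectured that every small abelian category has vanishing negative $K$-theory. Antieau, Gepner and Heller [AGH] extended the conjecture to stable $\infty$-categories with a bounded $t$-structure. They proved it in degree $-1$, and in all degrees when the heart is noetherian.

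Neeman [Ne2] disproved both conjectures with an abelian category having $K_{-2}\ne0$. Ramzi, Sosnilo and Winges [RSW] disproved the nonconnective theorem of the heart. Efimov [Ef] proved that theorem for homotopy $K$-theory $KH$, found its sharp range for $K$, and constructed abelian categories with nonzero Nil groups.

These counterexamples are categories of acyclic complexes or of effaceable functors. To my knowledge, no regular coherent ring was known to violate either theorem.

### New results

Say that a ring $S$ has *free kernels* if the kernel of every linear map $S^m\to S^n$ is free of finite rank. Such a ring is regular coherent, of weak global dimension at most $2$.

**Theorem A.** *Let $k$ be any field. There is a local $k$-algebra $S$, of cardinality $\max(|k|,\aleph_0)$, which is a unique factorization domain with free kernels and has the following properties.*

1. *For every $n\ge2$, the groups $K_{-n}(S)$ and $KH_{-n}(S)$ have $\mathbb Z$ as a direct summand.*
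2. *Suppose $\operatorname{char}k=0$, and let $n\ge-1$ and $m\ge1$. Then $K_n(S)\to K_n(S[t_1,\dots,t_m])$ is an isomorphism if and only if $m\le n+1$.*

This has several consequences.

* The category $\operatorname{Perf}(S)$ has a bounded $t$-structure and has nonzero $K$-theory in every degree below $-1$. So the noetherian hypothesis in the higher obstructions of [AGH] cannot be removed in any degree, even for affine schemes.
* The ring $S$ is not a filtered colimit of regular noetherian rings.
* In characteristic zero, $S[t_1,t_2]$ has a finitely generated projective module that is not stably free. The Bass–Quillen conjecture therefore does not extend to regular coherent rings, even stably.
* For countable $k$, the global dimension of $S$ is at most $3$ by [Je]. Weak dimension $2$ and global dimension $3$ are both minimal. Indeed, polynomial rings over a coherent ring of weak dimension $\le1$, or of global dimension $\le2$, are coherent [Gl, §7.3].
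* For $k=\mathbb Q$, the ring $S[t_1,t_2]$ has finite global dimension and $NK_1(S[t_1,t_2])\ne0$. This disproves Vogel's conjecture on Nil groups, as stated in [Bi].

Part (2) contradicts the assertion, which I understand to be made in [Vo1, Vo2], that the *nonconnective* Nil spectrum of a regular coherent ring is contractible. The connective statement is Waldhausen's theorem and is unaffected. To make this point easy to check, the proof of (2) is independent of §§4–5. I do not know whether homotopy invariance can fail in positive characteristic.

Theorem A comes from a construction that applies to every normal singularity. For an arbitrary ring $A$, define $H^*_{\rm cdh}(A,\mathbb Z)$ as the colimit over its finitely generated subrings.

**Theorem B.** *Every Krull domain $R$ is contained in a unique factorization domain $S$ with free kernels, with $|S|\le\max(|R|,\aleph_0)$, such that:*

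1. *$H^*_{\rm cdh}(R,\mathbb Z)\to H^*_{\rm cdh}(S,\mathbb Z)$ is an isomorphism;*
2. *if $R$ is noetherian of dimension $d<\infty$, then $K_{-d}(R)\to K_{-d}(S)$ is split injective;*
3. *if $R$ is local, then $S$ is local and dominates $R$;*
4. *if $\mathbb Q\subset R$, then $R\to S$ is pure, that is, $N\to N\otimes_RS$ is injective for every $R$-module $N$.*

The ring $S$ is the union of a tower in which each ring is, up to a localization, the ring of invariants of a product of general linear groups acting on the next. Part (1) rests on the following result.

**Theorem C.** *Let $G$ be a finite product of general linear group schemes over $\mathbb Z$, acting on an arbitrary ring $A$. Then $H^*_{\rm cdh}(A^G,\mathbb Z)\to H^*_{\rm cdh}(A,\mathbb Z)$ is an isomorphism.*

The construction of $S$ is a higher-rank version of the Cox ring, iterated in the manner of Hochster's modifications. The proof of Theorem C is a non-archimedean analogue of the retraction onto the Kempf–Ness set [KN, Ne1]. For non-archimedean Kempf–Ness theory, see Maculan [Mac]. The averaging homotopy of §5.1 follows Berkovich [Be].

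## 2. Making kernels free

### 2.1. Rings with a group action

Let $G=\prod GL_{r_i}$ be a finite product over $\mathbb Z$. Write $\mathbb Z[G]=\mathbb Z[h][\delta^{-1}]$, where $h$ denotes the matrix entries and $\delta$ is the product of the determinants. The leading coefficient of $\delta$ in any monomial order is $\pm1$. Hence $\mathbb Z[h]/(\delta)$ and $\mathbb Z[G]$ are free abelian groups.

A *$G$-ring* is a ring $A$ with an action of $G$ on $\operatorname{Spec}A$. We write its coaction $\Delta:A\to A\otimes\mathbb Z[G]$ as
$$\Delta f=\delta^{-d}\sum_\alpha f_\alpha h^\alpha,\qquad\text{that is,}\qquad f(h\xi)=\delta(h)^{-d}\sum_\alpha f_\alpha(\xi)h^\alpha. \tag{2.1}$$
The subgroup $W_f\subset A$ spanned by the $f_\alpha$ is independent of $d$. It is the smallest $G$-stable subgroup containing $f$.

We use three standard facts of invariant theory over $\mathbb Z$ [Se, FvdK, Al].

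* **(G1)** If $A$ is a finitely generated ring, so is $A^G$.
* **(G2)** If $I$ is a $G$-stable ideal, every element of $(A/I)^G$ has a positive power in the image of $A^G$.
* **(G3)** If $A$ is finitely generated, every geometric fibre of $\operatorname{Spec}A\to\operatorname{Spec}A^G$ is nonempty and contains exactly one closed orbit.

We also need infinite products $G$. Each $\Delta f$ involves only finitely many factors, so (2.1) still makes sense. For a finite set $E$ of factors, let $A_E$ be the subring fixed by all the other factors. Then $A$ is the filtered union of the $A_E$. The finite product $G_E$ acts on $A_E$ with ring of invariants $A^G$.

Call $f$ *primitive* if $W_f$ generates the unit ideal, and let $\Sigma$ be the set of primitive elements. Thus $f\in\Sigma$ exactly when $\Delta f$ is nonzero in the domain $(A/\mathfrak m)\otimes\mathbb Z[G]$ for every maximal ideal $\mathfrak m$. In particular, $\Sigma$ is multiplicatively closed.

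**Lemma 2.1.** *Let $A$ be a $G$-ring, where $G$ may be an infinite product.*

*(a) If $A^G$ is local, then $\Sigma^{-1}A$ is local and $A^G\to\Sigma^{-1}A$ is a local homomorphism.*

*(b) If $\mathbb Q\subset A$, then $A^G\to\Sigma^{-1}A$ is pure.*

*Proof.* (a) We claim that the sum of two proper $G$-stable ideals $I,J$ is proper. Suppose $I+J=A$. Passing to some $A_E$, we may assume that the product $G$ is finite. Apply (G2) to the idempotent $(1,0)$ of $A/(I\cap J)=A/I\times A/J$. We obtain $e\in A^G$ with $e\in J$ and $1-e\in I$. One of these two elements is a unit, a contradiction.

It follows that the non-primitive elements form an ideal, which is prime. An invariant is primitive exactly when it is a unit of $A$, or equivalently a unit of $A^G$. This proves (a).

(b) The Reynolds operator is an $A^G$-linear retraction $A\to A^G$. So if $v$ is a nonzero element of an $A^G$-module $N$, then $v\otimes1\ne0$ in $N\otimes_{A^G}A$. If $v\otimes f=0$, applying $\Delta$ gives $v\otimes f_\alpha=0$ for all $\alpha$. Hence $f$ is not primitive, and $v\otimes1$ survives the localization. ∎

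### 2.2. The frame extension

Let $R$ be a Krull domain with fraction field $F$. For $0\ne f\in R$ put $\ell_R(f)=\sum_{\operatorname{ht}\mathfrak p=1}v_{\mathfrak p}(f)$.

For each matrix $a:R^m\to R^n$, let $r(a)=\dim_F\ker(a\otimes F)$. Put $G=\prod_aGL_{r(a)}$, the product over all matrices.

Let $\mathfrak p$ be a prime of height $0$ or $1$. The module $N_{a,\mathfrak p}=\ker(a\otimes R_{\mathfrak p})$ is free of rank $r(a)$. Its bases are parametrized by the affine $R_{\mathfrak p}$-scheme $\operatorname{Isom}(R_{\mathfrak p}^{r(a)},N_{a,\mathfrak p})$. Let $Q_{\mathfrak p}$ be the tensor product over $R_{\mathfrak p}$ of the coordinate rings of these schemes, for all $a$.

The group $G$ acts on $Q_{\mathfrak p}$ by change of basis. Choosing bases identifies $Q_{\mathfrak p}$ with $R_{\mathfrak p}\otimes\mathbb Z[G]$. There are canonical equivariant inclusions $Q_{\mathfrak p}\subset Q_{\mathfrak p}\otimes_RF=Q_0$. Define
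$$R^\sharp=\bigcap_{\operatorname{ht}\mathfrak p\le1}Q_{\mathfrak p}\subset Q_0 .$$
This is a $G$-ring, because tensoring with the free abelian group $\mathbb Z[G]$ commutes with intersections.

**Proposition 2.2.**

*(a) The ring $R^\sharp$ is a Krull domain with $(R^\sharp)^G=R$, and $\ell_{R^\sharp}(f)\le\ell_R(f)$ for $0\ne f\in R$.*

*(b) For every matrix $a$ over $R$ there is an exact sequence $0\to(R^\sharp)^{r(a)}\to(R^\sharp)^m\xrightarrow{a}(R^\sharp)^n$.*

*(c) Every exact sequence $0\to R^r\to R^m\to R^n$ stays exact over $R^\sharp$.*

*Proof.* (a) We have $Q_0^G=F$ and $F\cap Q_{\mathfrak p}=R_{\mathfrak p}$. Hence $(R^\sharp)^G=R$.

For $\mathfrak p$ of height one, $Q_{\mathfrak p}=\{f\in Q_0:w_{\mathfrak p}(f)\ge0\}$. Here $w_{\mathfrak p}$ is the Gauss extension of $v_{\mathfrak p}$, computed using $R_{\mathfrak p}$-bases of the $N_{a,\mathfrak p}$.

A nonzero $f\in Q_0$ involves only finitely many matrices $a$. Fix $F$-bases of the corresponding kernels. For almost all $\mathfrak p$, each of these bases has entries in $R_{\mathfrak p}$ and a maximal minor that is a unit. It is then a basis of $N_{a,\mathfrak p}$. Also, for almost all $\mathfrak p$ the nonzero coefficients of $f$ in these coordinates are units. Thus $w_{\mathfrak p}(f)=0$ for almost all $\mathfrak p$. In particular, $R^\sharp\otimes_RF=Q_0$.

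The ring $Q_0$ is a localization of a polynomial ring over $F$, so it is factorial. Therefore $R^\sharp$ is defined in its fraction field by a family of discrete valuations of finite character: the $w_{\mathfrak p}$, and the valuations of the prime elements of $Q_0$. So $R^\sharp$ is a Krull domain, and the valuations of its height one primes belong to this family [Mat, §12]. Valuations of the second kind vanish on $F^\times$, which gives the inequality.

(b), (c) In (b), let $b$ be the tautological basis of $\ker a$. Its entries lie in every $Q_{\mathfrak p}$, hence in $R^\sharp$. In (c), let $b$ and $a$ be the two given matrices. In both cases
$$0\to Q_{\mathfrak p}^r\xrightarrow{b}Q_{\mathfrak p}^m\xrightarrow{a}Q_{\mathfrak p}^n$$
is exact for every $\mathfrak p$, since $Q_{\mathfrak p}$ is flat over $R$. Let $v\in(R^\sharp)^m$ satisfy $av=0$. There is a unique $w\in Q_0^r$ with $v=bw$. By uniqueness, $w$ lies in every $Q_{\mathfrak p}^r$, hence in $(R^\sharp)^r$. ∎

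Now define a tower of Krull domains and its union by
$$R^{(0)}=R,\qquad R^{(i+1)}=\Sigma^{-1}\big(R^{(i)}\big)^\sharp,\qquad S(R)=\bigcup_iR^{(i)}.$$

**Proposition 2.3.** *The ring $S=S(R)$ is a unique factorization domain with free kernels. It satisfies the cardinality bound and parts (3) and (4) of Theorem B.*

*Proof.* A matrix over $S$ is defined over some $R^{(i)}$. By Proposition 2.2(b), its kernel has a finite basis over $R^{(i+1)}$. By (c), this remains a basis at all later stages, and hence over $S$.

Suppose $0\ne f\in R^{(i)}$ is a product of $j$ nonunits of $S$. This factorization exists in some $R^{(i')}$, so $j\le\ell_{R^{(i')}}(f)\le\ell_{R^{(i)}}(f)$. Thus every nonzero nonunit is a product of irreducibles. For nonzero $f,g$, the ideal $fS\cap gS\cong\ker(f,-g)$ is free, hence principal. So least common multiples exist, irreducibles are prime, and $S$ is factorial.

The cardinality bound is clear. Parts (3) and (4) follow from Lemma 2.1, since both properties pass to the union. ∎

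## 3. Failure of homotopy invariance

Put $NK_n(A)=\operatorname{coker}(K_n(A)\to K_n(A[t]))$. We use three results of Cortiñas, Haesemeyer, Walker and Weibel [CHWW, Theorems 0.1 and 0.4, Proposition 2.5]. Let $A$ be any $\mathbb Q$-algebra.

* **(N1)** $K_n(A)=K_n(A[t_1,\dots,t_m])$ if and only if $NK_q(A)=0$ for $n-m<q\le n$.
* **(N2)** $H^1_{\rm cdh}(A,\mathcal O)\otimes_{\mathbb Q}t\mathbb Q[t]$ is a direct summand of $NK_{-1}(A)$. Here $H^1_{\rm cdh}(A,\mathcal O)$ is the colimit over the finitely generated $\mathbb Q$-subalgebras of $A$.
* **(N3)** $H^0_{\rm cdh}(U,\mathcal O)=\mathcal O(U)$ for every normal variety $U$ over $\mathbb Q$.

**Proposition 3.1.** *Let $S$ be a normal, regular coherent domain containing $\mathbb Q$. Suppose that $x,y,z\in S$ satisfy $x^4+y^4+z^4=0$ and*
$$z^3(xy)^j\notin(x^{j+1},y^{j+1})S\qquad\text{for all }j\ge0. \tag{3.1}$$
*Then $NK_n(S)=0$ for $n\ge0$, and $NK_{-1}(S)\ne0$. Consequently $S$ satisfies the conclusion of Theorem A(2).*

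*Proof.* For $n\ge1$ the vanishing is the theorem of Waldhausen and Swan [Wa, Sw].

For $n=0$, let $\mathcal N\subset\operatorname{Perf}(S[t])$ consist of the complexes that become acyclic on inverting $t$. It is the thick subcategory generated by $S[t]/t$, so its objects are perfect over $S$. Conversely, a complex $P$ of $S[t]$-modules that is perfect over $S$ is perfect over $S[t]$, because it is the cone of an endomorphism of $P\otimes_SS[t]$.

Since $S$ is regular coherent, this description shows that $\mathcal N$ is closed under the standard truncations. So $K_{-1}(\mathcal N)=0$ by [AGH, Theorem 1.1]. By localization, $K_0(S[t])\to K_0(S[t^{\pm1}])$ is onto. By Bass's fundamental theorem, $NK_0(S)$ is a summand of its cokernel, and so it vanishes.

We turn to degree $-1$. Let $X=\operatorname{Spec}\mathbb Q[x,y,z]/(x^4+y^4+z^4)$. Let $\widetilde X$ be the blow-up of the origin and $C$ its exceptional curve. The $x$-chart and the $y$-chart cover $\widetilde X$. The function
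$$c=\frac{z^3}{xy}=z\cdot\frac zx\cdot\frac zy$$
is regular on their intersection and vanishes along $C$. It therefore defines a class in $H^1(\widetilde X,\mathcal O)$ that restricts to zero on $C$.

By the Mayer–Vietoris sequence of the blow-up, the image of this class in $H^1_{\rm cdh}(\widetilde X,\mathcal O)$ lifts to some $\alpha\in H^1_{\rm cdh}(X,\mathcal O)$. On $U=D(x)\cup D(y)$, the class $\alpha$ is the image of the Čech class $[c]\in H^1_{\rm Zar}(U,\mathcal O)$.

Since $S$ is normal, it is the filtered union of its finitely generated normal $\mathbb Q$-subalgebras $B$ containing $x,y,z$. Let $U_B=D(x)\cup D(y)\subset\operatorname{Spec}B$. By (3.1), the class $[c]$ is nonzero in
$$H^1_{\rm Zar}(U_B,\mathcal O)=B_{xy}/(B_x+B_y).$$
By (N3) and the Leray spectral sequence, this group injects into $H^1_{\rm cdh}(U_B,\mathcal O)$. So $\alpha$ is nonzero in $H^1_{\rm cdh}(B,\mathcal O)$ for every $B$. Hence $H^1_{\rm cdh}(S,\mathcal O)\ne0$, and $NK_{-1}(S)\ne0$ by (N2).

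The last assertion now follows from (N1). ∎

## 4. Detecting negative K-theory on Berkovich spaces

For a ring $A$, let $\mathcal X(A)$ be the space of multiplicative ultrametric seminorms $x:f\mapsto|f|_x\in\mathbb R_{\ge0}$, with $|0|_x=0$ and $|1|_x=1$. It carries the topology of pointwise convergence. Put
$$M(A)=\{x\in\mathcal X(A):|f|_x\le1\text{ for all }f\in A\},\qquad H^n(A)=\check H^n(M(A),\mathbb Z).$$
The space $M(A)$ is compact Hausdorff, and $M$ takes filtered colimits of rings to inverse limits. By continuity of Čech cohomology, the covariant functor $H^n$ commutes with filtered colimits.

The next comparison is close to results of Molokov–Vologodsky [MV] in characteristic zero and of Dahlhausen [Da]. The compact spaces used in the proof are those of Thuillier [Th].

**Proposition 4.1.** *There is a natural isomorphism $H^n_{\rm cdh}(A,\mathbb Z)\cong H^n(A)$.*

*Proof.* It suffices to treat noetherian $A$ of finite dimension. Let $X$ be separated and of finite type over $A$, with a finite affine cover by schemes $\operatorname{Spec}A_i$ having intersections $\operatorname{Spec}A_{ij}$. Glue the $M(A_i)$ along their closed subsets $M(A_{ij})$. This gives a compact Hausdorff space $M(X)$, functorial in $X$. Its points are the morphisms $\operatorname{Spec}O_L\to X$ up to extension of $L$, where $L$ is a complete non-archimedean field, possibly trivially valued, with valuation ring $O_L$.

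Consider an elementary Nisnevich square or an abstract blow-up square. It is given by a map $X'\to X$ and an open, respectively closed, subscheme $Y\subset X$ with preimage $Y'$. An $O_L$-point of $X$ that does not factor through $Y$ lifts uniquely to $X'$. This is Hensel's lemma in the first case and the valuative criterion in the second.

Thus $M(X')\setminus M(Y')\to M(X)\setminus M(Y)$ is bijective. So $(M(X'),M(Y'))\to(M(X),M(Y))$ is a relative homeomorphism of compact pairs, and it induces an isomorphism on relative Čech cohomology. By Voevodsky's criterion [Voe], the presheaf $X\mapsto R\Gamma(M(X),\mathbb Z)$ satisfies cdh descent.

It remains to show that the map from the constant presheaf $\mathbb Z$ to this presheaf is a cdh-local equivalence. Henselian valuation rings form a conservative family of points for the cdh topology [GK]. By continuity, it suffices to show that $M(V)$ is acyclic for each valuation ring $V$. Intersecting $V$ with finitely generated subfields, we may assume that it has finite rank.

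Let $\mathfrak p_0\subset\dots\subset\mathfrak p_s$ be the primes of $V$. A point of $M(V)$ is either the trivial absolute value on some $V/\mathfrak p_i$, or a positive power of the absolute value of one of the rank one valuation rings $(V/\mathfrak p_{i-1})_{\mathfrak p_i}$. These powers form an arc joining the trivial absolute values at $\mathfrak p_{i-1}$ and $\mathfrak p_i$. So $M(V)$ is an interval or a point. ∎

On noetherian schemes of finite dimension, $KH$ is the cdh sheafification of connective $K$-theory [KST, §6]. The rank map therefore induces natural homomorphisms
$$\rho:K_{-n}(A)\longrightarrow KH_{-n}(A)\longrightarrow H^n(A).$$
They extend to all rings by filtered colimits. Kerz, Strunk and Tamme proved the following [KST, Theorem B and Corollary D]:
$$\rho:K_{-d}(A)\xrightarrow{\ \cong\ }H^d(A)\quad\text{if $A$ is noetherian of dimension }d. \tag{4.1}$$

## 5. Proof of Theorem C

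In this section a *valued field* is an algebraically closed field $L$ with a non-archimedean absolute value such that $|L|=\mathbb R_{\ge0}$. Its residue field is infinite. Every point of $\mathcal X(A)$ is induced by an $L$-point $\xi:A\to L$.

Two valued extensions of a field with an absolute value embed in a common one. So if two seminorms agree on a subring, they are induced by $L$-points that agree on that subring. We call this *amalgamation*.

### 5.1. Averaging

Let $A$ be a $G$-ring. In this subsection the product $G$ may be infinite. Expand the coaction around the identity matrix, as $\Delta f=\delta^{-d}\sum f'_\alpha(h-1)^\alpha$. For $x\in\mathcal X(A)$ and $t\in[0,1]$, put
$$|f|_{e_t(x)}=\max_\alpha|f'_\alpha|_x\,t^{|\alpha|}.$$
This is the composite of $\Delta$ with a Gauss seminorm for which $|\delta|=1$, so $e_t(x)\in\mathcal X(A)$. It depends continuously on $(x,t)$ and agrees with $x$ on $A^G$. Also $e_0(x)=x$.

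Write $\bar x=e_1(x)$. Then
$$|f|_x\le|f|_{e_t(x)}\le|f|_{\bar x}=\max_\alpha|f_\alpha|_x=\max_{w\in W_f}|w|_x. \tag{5.1}$$
In particular $\bar{\bar x}=\bar x$.

If $x$ is induced by an $L$-point $\xi$, write $\bar\xi=\bar x$. Since the residue field is infinite, $|f|_{\bar\xi}=\max_{u\in G(O_L)}|f(u\xi)|$. Hence $\overline{u\xi}=\bar\xi$ for $u\in G(O_L)$.

**Lemma 5.1.** *The map $H^*(A)\to H^*(\Sigma^{-1}A)$ is an isomorphism.*

*Proof.* The space $M(\Sigma^{-1}A)$ is the subspace of $M(A)$ on which $|f|=1$ for all $f\in\Sigma$. By (5.1), the homotopy $e_t$ preserves both spaces, and $e_1$ maps $M(A)$ into $M(\Sigma^{-1}A)$. So the inclusion is a homotopy equivalence. ∎

### 5.2. A convex function

From now on $G$ is a nontrivial finite product. Every $G$-ring is a filtered union of finitely generated $G$-stable subrings. So we may assume that $A$ is finitely generated. By (G1), so is $B=A^G$.

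Write $\mathcal X=\mathcal X(A)$ and $\mathcal Y=\mathcal X(B)$, and let $\pi:\mathcal X\to\mathcal Y$ be restriction. These spaces are metrizable, because the rings are countable.

Fix generators of $A$. Let $\mathcal X_c$ be the compact set on which they all have seminorm at most $c$. Define $\mathcal Y_c$ in the same way. For $1<c<c'$, the inclusion $\mathcal X_c\subset\mathcal X_{c'}$ is a homotopy equivalence, as one sees by raising seminorms to powers $t\in[\log c/\log c',1]$. Moreover $M(A)=\bigcap_{c>1}\mathcal X_c$. By continuity of Čech cohomology,
$$\check H^*(\mathcal X_c,\mathbb Z)\xrightarrow{\cong}H^*(A),\qquad \check H^*(\mathcal Y_c,\mathbb Z)\xrightarrow{\cong}H^*(B)\qquad(c>1). \tag{5.2}$$

Enumerate $A=\{a_1,a_2,\dots\}$. Choose $\varepsilon_j>0$ such that $\varepsilon_j|a_j|_{\bar x}\le2^{-j}$ for $x\in\mathcal X_j$, and set
$$\Phi(x)=\sum_j\varepsilon_j|a_j|_{\bar x}.$$
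This function is continuous, and $\Phi(\bar x)=\Phi(x)$. Its sublevel sets are compact by (5.1).

For $g\in G(L)$, let $\|g\|$ be the largest absolute value of an entry of $g$ or of $g^{-1}$. Then $\|g\|\ge1$, with equality exactly on $G(O_L)$.

Comparing coefficients in (2.1) shows that each $f_\alpha$ is a weight vector for the diagonal torus. That is, there is a character $\chi_\alpha$ such that
$$f_\alpha(a\xi)=\chi_\alpha(a)f_\alpha(\xi)\qquad\text{for diagonal }a\in G(L). \tag{5.3}$$

**Lemma 5.2.** *Let $\xi$ be an $L$-point, let $g_0,g_1\in G(L)$, and let $0<t<1$. There is $g_t\in G(L)$ with*
$$\|g_t\|\le\|g_0\|^{1-t}\|g_1\|^t,\qquad \Phi(g_t\xi)\le(1-t)\Phi(g_0\xi)+t\,\Phi(g_1\xi).$$
*The second inequality is strict unless $\overline{g_0\xi}=\overline{g_1\xi}$.*

*Proof.* Multiplying $g_i$ on the left by an element of $G(O_L)$ changes neither $\|g_i\|$ nor $\overline{g_i\xi}$. By the elementary divisor theorem over $O_L$, we may therefore assume $g_1=ag_0$ with $a$ diagonal.

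Choose a diagonal $a'$ whose entries have absolute values equal to the $t$-th powers of those of $a$. Put $g_t=a'g_0$. The absolute value of each entry of $g_t^{\pm1}$ is the weighted geometric mean of those of the corresponding entries of $g_0^{\pm1}$ and $g_1^{\pm1}$. This gives the first inequality.

By (5.3), the same holds for each $|f_\alpha(g_t\xi)|$. Hence
$$|f|_{\overline{g_t\xi}}\le|f|_{\overline{g_0\xi}}^{\,1-t}\,|f|_{\overline{g_1\xi}}^{\,t}\qquad\text{for all }f\in A.$$
Now apply the weighted arithmetic–geometric mean inequality to each term of $\Phi$. It is strict for any term at which the two seminorms differ. ∎

**Lemma 5.3.** *Let $\xi$ be an $L$-point, and let $O$ be the closed orbit in its fibre over $\operatorname{Spec}B$. There is $\eta\in O(L)$ with $|f|_{\bar\eta}\le|f|_{\bar\xi}$ for all $f$. Every point of $O(L)$ is a limit of points of $G(L)\xi$ in the topology of $L$.*

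*Proof.* By (G3), the Zariski closure of the orbit of $\xi$ contains $O$. By the Hilbert–Mumford criterion [Ke, Theorem 1.4], there are $g\in G(L)$ and a diagonal cocharacter $\lambda$ such that $\lim_{\tau\to0}\lambda(\tau)g\xi$ exists and lies in $O$. We may take $\lambda$ dominant. Then $\lambda(\tau)b\lambda(\tau)^{-1}$ has a limit in $G(L)$ for every upper triangular $b$.

By the Iwasawa decomposition, we can choose such a $b$ with $u=bg\in G(O_L)$. Then
$$\lambda(\tau)u\xi=\big(\lambda(\tau)b\lambda(\tau)^{-1}\big)\lambda(\tau)g\xi$$
has a limit $\eta\in O(L)$. By (5.3), each $f_\alpha(\eta)$ is either $0$ or $f_\alpha(u\xi)$. Since $\overline{u\xi}=\bar\xi$, the inequality follows.

The curve $\tau\mapsto\lambda(\tau)u\xi$ is polynomial, so $\eta$ is also its limit as $|\tau|\to0$. Translating by $G(L)$ gives the last assertion. ∎

Let $\mathcal Z=\mathcal X(A\otimes\mathbb Z[G])$. Its points are induced by pairs $(g,\xi)$. There are continuous maps $p,q:\mathcal Z\to\mathcal X$ and $\nu:\mathcal Z\to[1,\infty)$, given by
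$$p(g,\xi)=\xi,\qquad q(g,\xi)=\overline{g\xi},\qquad\nu(g,\xi)=\|g\|.$$
The map $(p,\nu)$ is proper, since $\mathbb Z[G]$ is generated by the entries of $h$ and $h^{-1}$.

**Lemma 5.4.** *The map $p$ is open.*

*Proof.* The space $\mathcal Z$ is open in $\mathcal X(A[h])$. So it suffices to show that $\mathcal X(A[T])\to\mathcal X(A)$ is open for every countable ring $A$. Let $U\subset\mathcal X(A[T])$ be open, let $z\in U$ lie over $x$, and let $x_n\to x$. By metrizability, it is enough to show that some $x_n$ lifts to $U$.

Represent $x_n$ by $\xi_n:A\to L_n$, and fix a nonprincipal ultrafilter $\omega$. Let $L$ be the ring of bounded sequences in $\prod L_n$, modulo those whose absolute values tend to $0$ along $\omega$. This is a valued field. It is algebraically closed because monic polynomials of fixed degree with bounded coefficients have bounded roots.

The point $\xi=(\xi_n):A\to L$ induces $x$. By amalgamation, $z$ is induced by $\xi$ together with an element $\tau$ of a valued extension of $L$.

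Shrink $U$ so that it is defined by conditions on the seminorms of finitely many polynomials $P_i\in A[T]$. Let $\{c_1,\dots,c_l\}\subset L$ be a nonempty finite set containing all roots of the nonzero $\xi(P_i)$. We claim that there is $b\in L$ with $|b-c_j|=|\tau-c_j|$ for all $j$.

Suppose that $r=|\tau-c_1|$ is the least of these distances. If $r=0$, take $b=c_1$. Otherwise, using the infinite residue field, choose $b$ with $|b-c_j|=r$ for every $j$ such that $|c_j-c_1|\le r$. For these $j$ we also have $|\tau-c_j|=r$. For the other $j$, both distances equal $|c_j-c_1|$. This proves the claim.

The point $(\xi,b)$ gives each $P_i$ the same seminorm as $z$ does, so it lies in $U$. Write $b=(b_n)$. Then $(\xi,b)$ is the $\omega$-limit of the points $(\xi_n,b_n)$. So $(\xi_n,b_n)\in U$ for $\omega$-almost all $n$. ∎

### 5.3. The homotopy

For $x\in\mathcal X$ and $1\le s<\infty$, define
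$$C(x,s)=q\big(\{z:p(z)=x,\ \nu(z)\le s\}\big),\qquad C(x,\infty)=\{y:\bar y=y,\ \pi(y)=\pi(x)\}.$$
These sets increase with $s\in[1,\infty]$, and $C(x,1)=\{\bar x\}$.

The relation $y\in C(x,s)$ is closed in $\mathcal X\times[1,\infty]\times\mathcal X$. At finite $s$ this follows from properness of $(p,\nu)$. At $s=\infty$ it follows from continuity of $\pi$ and of $y\mapsto\bar y$. In particular, $\Phi$ attains a minimum $\mu(x,s)$ on $C(x,s)$.

**Proposition 5.5.** *The minimum is attained at a unique point $\Psi(x,s)$. The map $\Psi:\mathcal X\times[1,\infty]\to\mathcal X$ is continuous.*

*Proof. Uniqueness.* Let $s<\infty$. By amalgamation, two minimizers have the form $\overline{g_0\xi}$ and $\overline{g_1\xi}$, where $\xi$ induces $x$ and $\|g_i\|\le s$. They coincide by Lemma 5.2.

Let $s=\infty$. Represent two minimizers $y_0,y_1$ by $L$-points in one fibre over $\operatorname{Spec}B$. Lemma 5.3 gives points $\eta_0,\eta_1$ of the closed orbit with $\bar\eta_i\le y_i$ as functions on $A$. Minimality forces $\bar\eta_i=y_i$. Since $\eta_0$ and $\eta_1$ lie in one orbit, Lemma 5.2 gives $y_0=y_1$.

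*Approximation.* Let $s>1$ and $\varepsilon>0$. We claim that there is $z\in\mathcal Z$ with
$$p(z)=x,\qquad\nu(z)<s,\qquad\Phi(q(z))<\mu(x,s)+\varepsilon. \tag{5.4}$$
For finite $s$, apply Lemma 5.2 with $g_0=1$, with $g_1$ a minimizing element, and with $t$ close to $1$.

For $s=\infty$, represent $x$ and the minimizer by points $\xi,\xi'$ of one fibre. As above, the minimizer is $\bar\eta$ for a point $\eta$ of the closed orbit. By Lemma 5.3, $\eta$ is a limit of points $g\xi$. The claim follows from continuity of $\Phi$.

*Continuity.* Let $(x_n,s_n)\to(x,s)$. We first show that
$$\limsup\mu(x_n,s_n)\le\mu(x,s). \tag{5.5}$$
If $s=1$, this holds because $\mu(x_n,s_n)\le\Phi(x_n)\to\Phi(x)=\mu(x,1)$.

If $s>1$, take $z$ as in (5.4), and choose $s'$ with $\nu(z)<s'<s$. By Lemma 5.4, the image under $p$ of the open set
$$\{\nu<s',\ \Phi\circ q<\mu(x,s)+\varepsilon\}$$
is a neighbourhood of $x$. For large $n$ it contains $x_n$, and $s_n>s'$. This proves (5.5).

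By (5.5), the points $\Psi(x_n,s_n)$ stay in a compact set. Every limit point lies in $C(x,s)$ and has $\Phi\le\mu(x,s)$. So every limit point equals $\Psi(x,s)$. ∎

Following $e_t$ by $\Psi(\cdot,s)$ gives a homotopy from the identity of $\mathcal X$ to $\Psi_\infty=\Psi(\cdot,\infty)$. We have $\pi\Psi_\infty=\pi$, and $\Psi_\infty(x)$ depends only on $\pi(x)$.

**Lemma 5.6.** *The map $\pi:M(A)\to M(B)$ is surjective.*

*Proof.* Represent a point of $M(B)$ by a homomorphism $B\to O_L$. Let $A'$ be the image of $A\otimes_BO_L$ in $A\otimes_BL$. It is torsion-free over $O_L$, and it is nonzero by (G3).

Write $O_L$ as a quotient of a polynomial ring $B[T_i]$. Then $A'$ is an equivariant quotient of $A[T_i]$, whose ring of invariants is $B[T_i]$. By (G2), every invariant of $A'$ has a power in $O_L$. So no element of the maximal ideal $\mathfrak m_L$ is invertible in $A'$. Finitely generated ideals of $O_L$ are principal, and therefore $\mathfrak m_LA'\ne A'$.

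Choose a prime $\mathfrak q\supset\mathfrak m_LA'$ and a minimal prime $\mathfrak q_0\subset\mathfrak q$. Torsion-freeness gives $\mathfrak q_0\cap O_L=0$. Let $V$ be a valuation ring dominating $(A'/\mathfrak q_0)_{\mathfrak q}$, and choose $0\ne\varpi\in\mathfrak m_L$. Localize $V/\bigcap_n\varpi^nV$ at the radical of $(\varpi)$. The result is a rank one valuation ring that dominates $O_L$ and receives a map from $A'$. Its absolute value, normalized to extend that of $L$, gives the required point of $M(A)$. ∎

*End of the proof of Theorem C.* A continuous surjection of compact Hausdorff spaces is a quotient map. So on $M(A)$ we have $\Psi_\infty=\sigma\pi$ for a continuous map $\sigma:M(B)\to\mathcal X$.

Choose $c>1$ such that the homotopy, restricted to $M(A)$, stays in $\mathcal X_c$. Choose $c'>1$ with $\pi(\mathcal X_c)\subset\mathcal Y_{c'}$. Consider
$$M(A)\xrightarrow{\ \pi\ }M(B)\xrightarrow{\ \sigma\ }\mathcal X_c\xrightarrow{\ \pi\ }\mathcal Y_{c'}.$$
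The composite of the first two maps is homotopic to the inclusion. The composite of the last two is the inclusion. By (5.2), both composites induce isomorphisms on Čech cohomology. Hence so does $\sigma$, and then so does the first map. Now apply Proposition 4.1. ∎

## 6. Proofs of Theorems B and A

### 6.1. Proof of Theorem B

Take $S=S(R)$. By Proposition 2.3, only (1) and (2) remain.

Theorem C applies to each of the subrings $(R^\sharp)_E$ of §2.1, whose ring of invariants is $R$. Passing to the union and using Lemma 5.1, we get
$$H^*(R)\cong H^*(R^\sharp)\cong H^*(R^{(1)}).$$
The same holds at each stage of the tower. This proves (1).

If $R$ is noetherian of dimension $d$, the composite
$$K_{-d}(R)\to K_{-d}(S)\xrightarrow{\rho}H^d(S)\cong H^d(R)$$
is the isomorphism (4.1). This proves (2). ∎

### 6.2. Explicit singularities

For $n\ge2$, put
$$R_n=k[x_0,\dots,x_n]/(x_0x_1\cdots x_n-s^{n+2}),\qquad s=x_0+\dots+x_n.$$
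Let $P_n$ be its local ring at the origin. It has dimension $n$.

**Lemma 6.1.** *The $k$-algebra $R_n$ is geometrically integral and geometrically normal. There is a surjection $H^n(P_n)\to\mathbb Z$.*

*Proof.* The equation is a sum of coprime forms of consecutive degrees, so it is irreducible over every field.

Put $u_i=x_i/s$. Then $s=u_0\cdots u_n$, and $R_n[1/s]$ is the localization of $k[u_0,\dots,u_n]/(\sum u_i-1)$ at $u_0\cdots u_n$. This is smooth. Where $s=0$, the partial derivatives are $\prod_{j\ne i}x_j$. So a singular point satisfies $s=x_i=x_j=0$ for some $i\ne j$, and the singular locus has dimension at most $n-2$. Serre's criterion gives normality over every field.

We now exhibit an essential sphere in $M(P_n)$. Let
$$D=\{t\in[0,1]^{n+1}:\max t_i=1\},\qquad\partial D=\{t\in D:\min t_i=0\}.$$
Radial projection identifies this pair with an $n$-simplex and its boundary.

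For $t\in D$, give $k[y_0,\dots,y_n]$ the Gauss seminorm that is trivial on $k$ and has $|y_i|=t_i$. Then $|\sum y_i|=1$. Substituting $u_i=y_i/\sum y_j$ and $x_i=u_i\prod_ju_j$, we obtain a point $\gamma(t)\in M(R_n)$. It depends continuously on $t$, and
$$|x_i|_{\gamma(t)}=t_i\prod_jt_j.$$

If $t\ne(1,\dots,1)$, then all $|x_i|<1$. If $t=(1,\dots,1)$, then $\gamma(t)$ is the trivial norm of the domain $R_n$. In both cases every function not vanishing at the origin has seminorm $1$. So $\gamma(t)\in M(P_n)$. On $\partial D$ all $|x_i|$ vanish, so $\gamma$ is constant there. We obtain a map
$$\gamma:D/\partial D\cong\mathbb S^n\longrightarrow M(P_n).$$

In the other direction, define $\theta:M(P_n)\to\mathbb R^{n+1}$ by $\theta=(|x_0|,\dots,|x_n|)$. The defining equation gives $\prod|x_i|\le(\max|x_i|)^{n+2}$. Hence $\theta$ misses the point $c=(\frac12,\dots,\frac12)$.

The composite $\theta\gamma(t)=(\prod t_j)\,t$ embeds $\mathbb S^n$ as the set
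$$\{v\in[0,\infty)^{n+1}:(\max v_i)^{n+2}=\textstyle\prod v_i\}.$$
This sphere contains the boundary of the bounded open set
$$\{v\in(0,\infty)^{n+1}:(\max v_i)^{n+2}<\textstyle\prod v_i\},$$
and that open set contains $c$. So $c$ lies in the bounded component of the complement of the sphere. By Alexander duality, $\theta\gamma:\mathbb S^n\to\mathbb R^{n+1}\setminus\{c\}$ has degree $\pm1$. Therefore $\gamma^*:H^n(P_n)\to H^n(\mathbb S^n,\mathbb Z)=\mathbb Z$ is onto. ∎

### 6.3. Proof of Theorem A

Let $R_1=k[x,y,z]/(x^4+y^4+z^4)$ if $\operatorname{char}k=0$, and let $R_1=k$ otherwise. Let $P_1$ be its local ring at the origin. Put
$$T_N=R_1\otimes_k\dots\otimes_kR_N,\qquad T=\bigcup_NT_N.$$

We check that $T$ is a Krull domain. All the factors are geometrically integral and geometrically normal. So each $T_N$ is a normal noetherian domain, and a height one prime $\mathfrak p$ of $T_N$ generates a height one prime in every later $T_{N'}$. Hence $T_{\mathfrak pT}$ is a discrete valuation ring with the same uniformizer as $(T_N)_{\mathfrak p}$. The ring $T$ is the intersection of all these valuation rings.

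If $0\ne f\in T_N$, then by flatness every height one prime of $T_{N'}$ containing $f$ is extended from $T_N$. So this family of valuation rings has finite character, and $T$ is Krull.

Let $R$ be the localization of $T$ at the ideal generated by all the variables. It is a local Krull domain. For each $n$, setting the other variables to zero gives a retraction $R\to P_n$ of the inclusion $P_n\to R$.

Put $S=S(R)$. By Proposition 2.3, it is a local unique factorization domain with free kernels, of cardinality $\max(|k|,\aleph_0)$.

(1) For $n\ge2$, consider
$$K_{-n}(P_n)\to K_{-n}(S)\to KH_{-n}(S)\to H^n(S)\cong H^n(R)\to H^n(P_n)\xrightarrow{\gamma^*}\mathbb Z.$$
By naturality, the composite is $\gamma^*\rho$. It is onto by (4.1) and Lemma 6.1. So $K_{-n}(S)$ and $KH_{-n}(S)$ surject onto $\mathbb Z$, and both surjections split.

(2) Suppose $\operatorname{char}k=0$. The ring $R_1$ is free over $k[x,y]$ with basis $1,z,z^2,z^3$. Hence $z^3(xy)^j\notin(x^{j+1},y^{j+1})R_1$ for all $j\ge0$.

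This remains true in $P_1$, because the ideal is primary to the origin. It remains true in $R$ because of the retraction $R\to P_1$. It remains true in $S$ because $R\to S$ is pure. Thus (3.1) holds, and Proposition 3.1 completes the proof. ∎
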